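\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title{Chevalley groups of polynomial rings over regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a Chevalley--Demazure group scheme of isotropic rank $\ge 2$, with elementary subgroup $E$. We show that
$G(R[x_1,\ldots,x_n])=G(R)E(R[x_1,\ldots,x_n])$ for every regular ring $R$. This settles the $K_1$-analogue of the
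Bass--Quillen conjecture for Chevalley groups. The new case is that of ramified regular local rings of mixed
characteristic. We give applications to discrete Hodge algebras and to Laurent polynomial rings.
\end{abstract}

\maketitle

\section{Introduction}

The study of the equality
\begin{equation}\label{eq:main}
G(R[x_1,\ldots,x_n])=G(R)E(R[x_1,\ldots,x_n])
\end{equation}
for a regular ring $R$ goes back to A. Suslin~\cite{Sus}. He proved it for $G=\SL_N$, $N\ge 3$, when $\dim R\le 1$ or
$N\ge\dim R+2$. The question whether it holds for all regular rings is the $K_1$-analogue of the Bass--Quillen
conjecture. T. Vorst~\cite{Vo} treated $\SL_N$ over regular rings essentially of finite type over a field, and
E. Abe~\cite{Abe} extended this to many other Chevalley groups. F. Grunewald, J. Mennicke and L. Vaserstein~\cite{GMV}
treated $\Sp_{2N}$ over Dedekind domains. For all Chevalley groups of isotropic rank $\ge 2$, A. Stavrova
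proved~\eqref{eq:main} when $R$ contains a field~\cite{St14}, when $R$ is a Dedekind domain, and when $R$ is
geometrically regular over a Dedekind domain with perfect residue fields~\cite{St20}, \cite[Theorem 2.6]{St24}.

The results for rings of higher dimension rest on the methods of H. Lindel~\cite{Li} and D. Popescu~\cite{Po}, which
require smoothness over a base of dimension $\le 1$. They do not apply to a general ramified regular local ring, that is,
one of mixed characteristic $(0,p)$ with $p\in\mm^2$. We remove this restriction.

Our terminology follows~\cite{St20}. A Chevalley--Demazure group scheme is a split reductive group scheme over $\ZZ$. It has
isotropic rank $\ge 2$ if its root system has no component of rank one. The group $E(A)\le G(A)$ is generated by the root
subgroups, and $K_1^G(A)=G(A)/E(A)$. Rings are commutative, and regular rings are Noetherian.

\begin{thm}\label{thm:main}
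Let $R$ be a regular ring, and let $G$ be a Chevalley--Demazure group scheme of isotropic rank $\ge 2$. Then
$G(R[x_1,\ldots,x_n])=G(R)E(R[x_1,\ldots,x_n])$ for all $n\ge 1$.
\end{thm}

The theorem fails for $\SL_2$ over $\ZZ$~\cite{Cohn}. To our knowledge it is new already for $G=\SL_3$ and
$R=\ZZ_p[[a,b,c]]/(p-a^2-b^3-c^5)$.

\begin{cor}
If $R$ is a regular semilocal ring and $G$ is simply connected of isotropic rank $\ge 2$, then
$G(R[x_1,\ldots,x_n])=E(R[x_1,\ldots,x_n])$.
\end{cor}
\begin{proof}
One has $G(R)=E(R)$ by~\cite[Proposition 2.1]{St24} and the case of fields.
\end{proof}

A discrete Hodge algebra over $R$ is a quotient of $R[x_1,\ldots,x_n]$ by a monomial ideal. It is called square-free if
the monomials can be chosen square-free.

\begin{cor}
Let $R$ and $G$ be as in Theorem~\ref{thm:main}, and let $A$ be a discrete Hodge algebra over $R$. If $A$ is square-free
or $G$ is simply connected, then $G(A)=G(R)E(A)$.
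\end{cor}
\begin{proof}
In the square-free case, \cite[Theorem 1.3]{St-dh} deduces this from~\eqref{eq:main}. In the simply connected case, apply
this to $A_{\mathrm{red}}$ and use~\cite[Proposition 2.1]{St24}.
\end{proof}

The next statement extends~\cite[Theorem 1.3]{St24} to all regular rings.

\begin{cor}
Let $R$ be a regular ring and let $G$ be simply connected of isotropic rank $\ge 2$. The map
$K_1^G(R[x_1^{\pm1},\ldots,x_n^{\pm1}])\to K_1^G\bigl(R((x_1))\ldots((x_n))\bigr)$ is injective, and it is bijective for $n=1$.
\end{cor}
\begin{proof}
Put $A=R[x_2^{\pm1},\ldots,x_n^{\pm1}]$. By Theorem~\ref{thm:main} and~\cite[Lemma 2.5]{St24}, the map
$K_1^G(A[x_1^{\pm1}])\to K_1^G(A((x_1)))$ is bijective. It factors through
$K_1^G(R((x_1))[x_2^{\pm1},\ldots,x_n^{\pm1}])$. Since $R((x_1))$ is regular, we conclude by induction.
\end{proof}

Let us describe the proof. An element $g\in G(R[t])$ with $g(0)=1$ is an $R$-point of a Schubert variety in the affine
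Grassmannian. If this point factored through an affine space over $\ZZ$, then $g$ would be elementary by the theorem
of~\cite{St20} for $R=\ZZ$. Demazure resolutions provide such factorizations locally for the cdh topology, and the problem
is to descend to $R$. In \S\S\,\ref{sec:split}--\ref{sec:cdh} we construct a space that records such factorizations and
study its excision properties. In \S\,\ref{sec:van} we show that on regular rings it agrees with its cdh sheafification.
This is the main step. It uses no resolution of singularities and no base ring: we remove the regular parameters one at a
time by following an obstruction along shrinking discs. The proof is completed in \S\,\ref{sec:main}.

Several ideas come from elsewhere. The splitting argument of \S\,\ref{sec:split} is D. Quillen's~\cite{Q}. Resolving a ring
by free rings to obtain homotopy invariants of linear groups is due to S. Gersten~\cite{Ge}. Valuation rings replace
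resolution of singularities in, for example,~\cite{KM,EHIK}. The induction of \S\,\ref{sec:van} is modelled on the
computation of the metric cohomology of a polydisc by W. Bartenwerfer and M. van der Put~\cite{Ba,vdP}, whose relation to
the Bass--Quillen problem appears in~\cite{KST}. Its last step resembles S. MacLane's method of key polynomials~\cite{McL}.

\section{Splitting lemmas}\label{sec:split}

From now until the last proof of the paper, $G$ is simply connected, and we fix a closed embedding $G\subset\SL_N$. For a
ring $B$ put
$$
X(B)=\{g\in G(B[t]) : g(0)=1\}.
$$
Let $\Gr$ be the affine Grassmannian of $G$ over $\ZZ$, the sheaf quotient of $G(B((z)))$ by $G(B[[z]])$. The map
$X\to\Gr$, $g(t)\mapsto g(z^{-1})$, is an open immersion; see~\cite[\S 2]{Fa} or~\cite[\S 3]{HLR}.

Let $\Lambda_0\subset\Lambda$ be the monoid rings over $\ZZ$ of $\QQ_{\ge0}\subset\RR_{\ge0}$. We write their monomials as
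$u^\gamma$, and $u=u^1$. In any $\Lambda_0$-algebra, $I$ denotes the ideal generated by all $u^\eps$, $\eps>0$. We call a
$\Lambda_0$-algebra $B$ \emph{torsion-free} if $u$ is not a zero divisor in $B$. For such $B$ put
$$
X^+(B)=\{g\in X(B) : g\equiv 1 \bmod I\},\qquad Q(B)=X(B_u)/X^+(B).
$$
The group $X^+(B)$ consists of the elements $g(u^\eps t)$ with $g\in X(B)$ and $\eps>0$. Hence
\begin{equation}\label{eq:plus}
X^+(B)\cong\colim_{\eps\to0}X(B),
\end{equation}
where the transition maps are the substitutions $t\mapsto u^{\eps-\eps'}t$.

A commutative square of groups $(H;H_1,H_2;H_{12})$, with maps $H\to H_i\to H_{12}$, will be called \emph{exact} if it is a
pullback and $H_{12}$ is the product of the images of $H_1$ and $H_2$.

\begin{lem}\label{lem:dil}
Let $B$ be a domain, $0\neq s\in B$ and $h\in G(B_s[z])$. There is $k$ such that $h(\lambda z)^{-1}h(\mu z)\in G(B[z])$
for all $\lambda,\mu\in B$ with $\lambda\equiv\mu\bmod s^k$.
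\end{lem}
\begin{proof}
For indeterminates $\lambda,w$ we have $h(\lambda z)^{-1}h((\lambda+w)z)=1+wM$, where $M$ is a matrix over
$B_s[\lambda,w,z]$. Choose $k$ so that $s^kM$ has no denominators.
\end{proof}

\begin{lem}\label{lem:zar}
Let $B$ be a domain and $aB+bB=B$. The square $(X(B);X(B_a),X(B_b);X(B_{ab}))$ is exact. If $B$ is also a torsion-free
$\Lambda_0$-algebra, the same holds for $X^+$.
\end{lem}
\begin{proof}
The square is a pullback, and we may assume $ab\ne0$. Let $h\in X(B_{ab})$. For large $k$ choose $\lambda\in b^kB$ with
$1-\lambda\in a^kB$. By Lemma~\ref{lem:dil}, $h(\lambda t)\in X(B_a)$ and $h(\lambda t)^{-1}h(t)\in X(B_b)$. For $X^+$
use~\eqref{eq:plus}.
\end{proof}

The next lemma is an algebraic form of Cartan's lemma for the cover of a disc by an annulus and a smaller disc.

\begin{lem}\label{lem:cartan}
Let $P_0$ be a polynomial ring over $\Lambda$, and let $\pi=u^\delta$, $\delta>0$. Put
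$$
P=P_0[\pi z],\qquad U=P_0[\pi z,z^{-1}],\qquad D=P_0[z],\qquad C=P_0[z^{\pm1}].
$$
Then the square $(X^+(P);X^+(U),X^+(D);X^+(C))$ is exact.
\end{lem}
\begin{proof}
Comparing monomials gives $IU\cap ID=IP$, so the square is a pullback. Let $h\in X^+(C)$. Put $B=P_0[t]$. Then
$h\in G(B[z^{\pm1}])$, and $h\equiv1\bmod u^\eps t$ for some $\eps>0$. Since $X$ is open in $\Gr$, there is
$\theta\in1+u^\eps tB$ such that
$$
h=h_-h_+,\qquad h_-\in G(B_\theta[z^{-1}]),\qquad h_+\in G(B_\theta[z]),\qquad h_+(0)=1.
$$
Such a factorization is unique over any ring, so $h_\pm\equiv1\bmod u^\eps t$.

The elements $\pi$ and $\theta$ generate the unit ideal of $B$. Choose $\lambda\in\pi B$ with $\lambda\equiv1\bmod\theta^k$,
where $k$ is large. By Lemma~\ref{lem:dil}, $h_2=h_+(\lambda z)^{-1}h_+(z)$ lies in $G(B[z])=G(D[t])$. The element
$h_1=hh_2^{-1}=h_-h_+(\lambda z)$ has entries in $C[t]\cap U[t]_\theta$. This intersection is $U[t]$, because $C[t]/U[t]$ is
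a $u$-power torsion module, on which $\theta$ acts bijectively. Finally, $h_1$ and $h_2$ are congruent to $1$ modulo
$u^\eps t$ in $U[t]_\theta$ and $D[t]_\theta$ respectively, and $\theta\equiv 1\bmod u^\eps t$. Hence $h_1\in X^+(U)$ and
$h_2\in X^+(D)$.
\end{proof}

Below, limits, colimits, fibres and cartesian squares of spaces are understood in the homotopy sense.

\begin{lem}\label{lem:exact}
A levelwise exact square of simplicial groups is cartesian. If it contains a levelwise exact square of simplicial
subgroups, then the square of coset spaces is cartesian.
\end{lem}
\begin{proof}
The map $H_1\times H_2\to H_{12}$, $(h_1,h_2)\mapsto h_1h_2^{-1}$, is a principal fibration with group $H$. So the square is
cartesian. As this map is onto on $\pi_0$, the square of classifying spaces is cartesian as well. A coset space $H/H'$ is
the fibre of $BH'\to BH$.
\end{proof}

\section{Polynomial resolutions}\label{sec:res}

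We use non-abelian derived functors~\cite[\S 5.5.8]{Lu}. For a ring $A$ put $LX(A)=|X(P_\bullet)|$, where $P_\bullet\to A$
is a simplicial resolution by polynomial rings over $\ZZ$. For a $\Lambda_0$-algebra $A$ put $LQ(A)=|Q(P_\bullet)|$, where
$P_\bullet\to A$ is a resolution by polynomial rings over $\Lambda_0$. These functors commute with filtered colimits, and
$LQ(A)\simeq|LQ(B_\bullet)|$ for every simplicial resolution $B_\bullet\to A$; likewise for $LX$. There are natural maps
$LX(A)\to X(A)$ and, for torsion-free $A$, $LQ(A)\to Q(A)$.

Call a ring \emph{standard} if it is a filtered colimit of rings of the form $\ZZ[x_1,\ldots,x_n][1/a]$. Localizations of
standard rings and polynomial rings over them are standard. The positive cone of a totally ordered abelian group is a
filtered union of finitely generated free monoids~\cite[Theorem 6.1.31]{GR}, so its monoid ring is standard. In particular,
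$\Lambda_0$ and $\Lambda$ are standard.

\begin{lem}\label{lem:std}
If $B$ is standard, then $LX(B)\simeq X(B)$. If $B$ is moreover a torsion-free $\Lambda_0$-algebra, then $LQ(B)\simeq Q(B)$.
\end{lem}
\begin{proof}
For the first claim we may assume $B=P_a$ with $P=\ZZ[x_1,\ldots,x_n]$. Put $S=P[w]$ and $f=aw-1$, so that $B=S/f$.
Consider the simplicial ring $n\mapsto\ZZ[z_0,\ldots,z_n]$ with $\varphi^*z_i=\sum_{\varphi(j)=i}z_j$. It is the symmetric
algebra of a contractible simplicial free abelian group, so it is simplicially homotopy equivalent to $\ZZ$. Via
$f\mapsto\sum z_i$ it is a polynomial resolution of $\ZZ[f]/f$ over $\ZZ[f]$. Therefore
$$
T_n=S[z_0,\ldots,z_n]/(z_0+\dots+z_n-f)
$$
is a polynomial resolution of $B$. By Lemmas~\ref{lem:zar} and~\ref{lem:exact},
$$
|X(T_\bullet)|\simeq|X(T_{\bullet,a})|\times_{|X(T_{\bullet,af})|}|X(T_{\bullet,f})|.
$$
Rescaling the $z_i$ identifies $T_{\bullet,f}$ with $S_f[\Delta^\bullet]$, the ring of functions on the algebraic simplices.
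The homotopy $g(t)\mapsto g(\tau t)$ contracts $|X(S_f[\Delta^\bullet])|$. The same applies to $T_{\bullet,af}$. Since
$S_a=B[f]$, we have $T_{\bullet,a}=B[z_0,\ldots,z_\bullet]$, which is simplicially homotopy equivalent to $B$. Thus
$|X(T_\bullet)|\simeq X(B)$.

For the second claim let $P_\bullet\to B$ be a polynomial resolution over $\Lambda_0$. All the rings $P_n$ and $P_{n,u}$ are
standard. So $|X(P_\bullet)|\simeq X(B)$ and $|X(P_{\bullet,u})|\simeq X(B_u)$. By~\eqref{eq:plus}, also
$|X^+(P_\bullet)|\simeq X^+(B)$. Now pass to cosets.
\end{proof}

Thus $LQ(A)\simeq|Q(B_\bullet)|$ for every resolution of $A$ by torsion-free standard $\Lambda_0$-algebras.

\begin{lem}\label{lem:trunc}
Let $A\to A'$ be a map of torsion-free $\Lambda_0$-algebras with $A/u^n\cong A'/u^n$ for all $n$. Then $LQ(A)\simeq LQ(A')$.
\end{lem}
\begin{proof}
For a polynomial $\Lambda_0$-algebra $P$, let $Q_n(P)\subset Q(P)$ consist of the cosets of those $g$ for which $u^ng$ and
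$u^ng^{-1}$ have entries in $P[t]$. If two maps $f,f'\colon P\to P'$ agree modulo $u^{2n+1}$, then for such $g$
$$
f(g)^{-1}f'(g)=1+f(g)^{-1}\bigl(f'(g)-f(g)\bigr)\in X^+(P').
$$
So $Q_n$ factors through a functor on polynomial algebras over $\Lambda_0/u^{2n+1}$. Consequently $LQ_n(A)$ is a functor of
$A\otimes^L_{\Lambda_0}\Lambda_0/u^{2n+1}=A/u^{2n+1}$. It remains to note that $LQ=\colim_nLQ_n$.
\end{proof}

We now introduce annuli. Let $B$ be a torsion-free $\Lambda$-algebra, and let $y\in B$ be a non-zero-divisor modulo every
$u^\gamma$, $\gamma>0$. For $0\le a\le b<\infty$ put
$$
\Lambda[y]_{[a,\infty]}=\Lambda[y/u^a],\qquad\Lambda[y]_{[a,b]}=\Lambda[y/u^a,u^b/y],
$$
and for each of these intervals $\sigma$ put $B_\sigma=B\otimes_{\Lambda[y]}\Lambda[y]_\sigma$. Explicitly,
$$
B_{[a,\infty]}=B[z]/(u^az-y),\qquad B_{[a,b]}=B_{[a,\infty]}[w]/(zw-u^{b-a}).
$$
In each case we divide by an element that is a non-zero-divisor, and remains one modulo $u^\gamma$ for small $\gamma$. Hence
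$B_\sigma$ is torsion-free and agrees with the derived tensor product. An inclusion $\sigma'\subset\sigma$ gives a map
$B_\sigma\to B_{\sigma'}$.

Let $F$ be a presheaf of spaces on these intervals. For a subdivision $S=\{0=s_0<s_1<\dots<s_m<\infty\}$ put
$$
F(S)=F([s_0,s_1])\times_{F([s_1,s_1])}F([s_1,s_2])\times\dots\times_{F([s_m,s_m])}F([s_m,\infty]).
$$
These spaces form a filtered system under refinement. For $F(\sigma)=\Phi(B_\sigma)$ we write $\Phi(B;S)$.

Call a functor $\Phi$ from algebras over some $\Lambda_0$-algebra to spaces \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $\Phi$ commutes with filtered colimits and is a Zariski sheaf. (So it extends to quasi-compact quasi-separated schemes.)
\item[(A2)] $\Phi(B)$ is contractible if $u$ is invertible in $B$.
\item[(A3)] If $B$ is torsion-free and $s\in B$ divides every $u^\eps$, $\eps>0$, then $\Phi(B)\simeq\Phi(B_s)$.
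\item[(A4)] For $(B,y)$ as above, $\Phi(B)\to\colim_S\Phi(B;S)$ is an equivalence.
\end{enumerate}
Finite limits of admissible functors, in particular fibres, are admissible. If $\Phi$ is admissible, so is $B\mapsto\Phi(B_f)$
for any $f$ in the base ring.

Let $\Lambda_1=\Lambda_0[s,\,u^\eps/s^n:\eps>0,\ n\ge0]$. It is the monoid ring of the positive cone of $\QQ\times\ZZ$ with
the lexicographic order. A pair $(B,s)$ as in (A3) is a $\Lambda_1$-algebra.

\begin{lem}\label{lem:LQ}
The functor $LQ$ is admissible. Moreover, $LQ(B)\simeq LQ(B_s)$ for every $\Lambda_1$-algebra $B$.
\end{lem}
\begin{proof}
(A1) Let $aa'+bb'=1$ in $B$. Resolve $B$ by polynomial rings over $\Lambda_0[a,b,a',b'][1/(aa'+bb')]$, where the four
letters are now indeterminates. By Lemmas~\ref{lem:zar}, \ref{lem:exact} and~\ref{lem:std}, $LQ$ takes the square
$(B;B_a,B_b;B_{ab})$ to a cartesian square. Also $LQ(0)$ is contractible. This implies Zariski descent~\cite[\S\S 2--3]{AHW}.

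(A2) Resolve $B$ by polynomial rings $P$ over $\Lambda_0[1/u]$. For these, $Q(P)$ is a point.

(A3) Resolve a $\Lambda_1$-algebra $B$ by polynomial rings $P$ over $\Lambda_1$. The rings $P$ and $P_s$ are standard and
torsion-free. They have the same localization at $u$ and the same ideal $I$. Hence $Q(P)=Q(P_s)$.

(A4) Let $P_\bullet\to B$ be a polynomial resolution over $\Lambda[y]$. Then $P_{\bullet,\sigma}$ resolves $B_\sigma$, and we
have a map of presheaves
$$
F(\sigma)=LQ(B_\sigma)\simeq|LQ(P_{\bullet,\sigma})|\longrightarrow|Q(P_{\bullet,\sigma})|=F'(\sigma).
$$
By Lemma~\ref{lem:std} it is an equivalence for $\sigma=[a,a]$ and $\sigma=[a,\infty]$. It also becomes an equivalence in
the colimit over $\sigma=[a,b]$ as $b\downarrow a$, or as $a\uparrow b$. Indeed, in these colimits $P_{n,\sigma}$ becomes a
polynomial ring over the monoid ring of the positive cone of $\RR\times\ZZ$, ordered lexicographically.

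Apply Lemma~\ref{lem:cartan} to $P=P_{n,[a,\infty]}$, $z=y/u^b$, $\pi=u^{b-a}$. The corresponding square of the groups
$X((-)_u)$ is trivially exact, since $P_u=D_u$ and $U_u=C_u$. So Lemma~\ref{lem:exact} gives
$F'([a,\infty])\simeq F'([a,b])\times_{F'([b,b])}F'([b,\infty])$. By induction, $LQ(B)\simeq F'([0,\infty])\simeq F'(S)$ for
every $S$. It remains to show that $\colim_SF(S)\to\colim_SF'(S)$ has contractible fibres.

Fix a point of $F'([0,\infty])$, and let $\Xi(\sigma)$ be the fibre of $F(\sigma)\to F'(\sigma)$ over it. The fibre of
$F(S)\to F'(S)$ is $\prod_{i<m}\Xi([s_i,s_{i+1}])$. It is nonempty for the trivial subdivision. Consider a map from a sphere
to $\Xi([s_i,s_{i+1}])$. Its restriction to every sufficiently small one-sided neighbourhood of any given point is
null-homotopic. By compactness, it is null-homotopic on each interval of some subdivision of $[s_i,s_{i+1}]$. So the colimit
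of the fibres is contractible.
\end{proof}

\section{Passage to the cdh topology}\label{sec:cdh}

Let $\HH$ be the cdh sheafification of $LQ$ on finitely presented $\Lambda_0$-schemes, extended by filtered colimits to all
quasi-compact quasi-separated $\Lambda_0$-schemes. We recall the following facts from~\cite[\S 2.1 and Theorem B]{EHIK}.

A cdh sheaf that commutes with filtered colimits of rings takes Nisnevich squares and abstract blow-up squares to cartesian
squares. In particular, it does not distinguish a ring from its reduction. The points of the cdh topos are the henselian
valuation rings, so $LQ(W)\simeq\HH(W)$ for every such ring $W$. Over a base ring of finite valuative dimension the cdh topos
is hypercomplete and locally coherent. Hence, over such a base, a map between sheaves of this kind is an equivalence as soon
as it is one on henselian valuation rings. This applies to any domain of finite transcendence degree over $\ZZ$.

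\begin{lem}\label{lem:H}
The functor $\HH$ is admissible.
\end{lem}
\begin{proof}
(A1) holds by construction, and (A2) can be checked on henselian valuation rings over $\Lambda_0[1/u]$. A nonzero localization
of a henselian valuation ring is again one. So by Lemma~\ref{lem:LQ} the map $\HH(B)\to\HH(B_s)$ of sheaves on
$\Lambda_1$-algebras is an equivalence. This gives (A3). Taking $s=0$, we also see that $\HH$ is contractible on schemes over
$\Lambda_0/I$, and hence on all schemes on which $u=0$.

For $a<b$, the spectra of $B_{[a,b]}$ and $B_{[b,\infty]}$ are the two standard charts of the subscheme
$u^{b-a}Z_1=(y/u^a)Z_0$ of the projective line over $B_{[a,\infty]}$. They intersect in $\Spec B_{[b,b]}$. This subscheme is
proper over $B_{[a,\infty]}$, and the projection is an isomorphism where $u\ne0$. Descent for the abstract blow-up with centre
$u=0$ gives
$$
\HH(B_{[a,\infty]})\simeq\HH(B_{[a,b]})\times_{\HH(B_{[b,b]})}\HH(B_{[b,\infty]}).
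$$
Hence $\HH(B)\simeq\HH(B;S)$ for every $S$.
\end{proof}

Let $A$ be a local torsion-free $\Lambda$-algebra whose maximal ideal $\mm$ contains $u,y_1,\ldots,y_d$. We say that $A$ has
\emph{type $d$}, with \emph{parameters} $y_1,\ldots,y_d$, if for all $\gamma>0$
\begin{enumerate}
\item[(i)] $y_1,\ldots,y_d$ is a regular sequence on $A/u^\gamma$;
\item[(ii)] every element of $A/(u^\gamma,y_1,\ldots,y_d)$ is a unit times $u^\beta$, for some $0\le\beta\le\gamma$.
\end{enumerate}
Then $\mm=(I,y_1,\ldots,y_d)$. It suffices to check (i) for small $\gamma$, because $A/u^{\gamma+\gamma'}$ is an extension of
$A/u^\gamma$ by $A/u^{\gamma'}$. It suffices to check (ii) for one $\gamma$: modulo the parameters, any element is then either
a unit times $u^\beta$ or a multiple of $u^\gamma$, and in the second case we repeat the argument.

\begin{lem}\label{lem:type0}
If $A$ has type $0$, then $LQ(A)\simeq\HH(A)$.
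\end{lem}
\begin{proof}
Let $\nn=\bigcap_nu^nA$. By (ii), $V=A/\nn$ is a torsion-free valuation ring of rank one. Let $V^h$ be its henselization.
Lemma~\ref{lem:trunc} gives $LQ(A)\simeq LQ(V^h)\simeq\HH(V^h)$. Nisnevich descent and (A2) give $\HH(V)\simeq\HH(V^h)$. It
remains to prove that $\HH(A)\simeq\HH(A/\nn)$.

Let $\Lambda_2=\Lambda_0[a/u^n:n\ge0]$ with $a$ an indeterminate, and let $\nn_2$ be the ideal generated by the $a/u^n$. We
claim that $\HH(B)\simeq\HH(B/\nn_2B)$ for every $\Lambda_2$-algebra $B$. We may assume that $B$ is a henselian valuation
ring. The claim is clear if $u$ is zero or a unit in $B$. Otherwise the radical $\mathfrak q$ of $\nn_2B$ is a prime ideal
contained in $\bigcap_nu^nB$, and Lemma~\ref{lem:trunc} yields
$$
\HH(B)\simeq LQ(B)\simeq LQ(B/\mathfrak q)\simeq\HH(B/\mathfrak q)\simeq\HH(B/\nn_2B).
$$
Every element of $\nn$ is the image of $a$ under a map $\Lambda_2\to A$, which sends $\nn_2$ into $\nn$. Apply the claim to
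finitely many elements of $\nn$ in succession and pass to the colimit.
\end{proof}

\section{A vanishing theorem}\label{sec:van}

The group $G$ plays no role in the next theorem.

\begin{thm}\label{thm:van}
Let $A$ have type $d$, with parameters $y_1,\ldots,y_d$. Let $\Theta$ be an admissible functor on $A$-algebras. Assume that
$\Theta(B)$ is contractible whenever $B$ has type $0$, and whenever some $y_i$ is invertible in $B$. Then $\Theta(A)$ is
contractible.
\end{thm}
\begin{proof}
We use induction on $d$, the case $d=0$ being a hypothesis. Let $d\ge1$ and $J=(y_2,\ldots,y_d)$. By induction, $\Theta$ is
contractible on every $A$-algebra of type $d-1$ with parameters $y_2,\ldots,y_d$.

Suppose that a map $\alpha\colon S^n\to\Theta(A)$, $n\ge-1$, does not extend to the ball. (Here $S^{-1}=\varnothing$, so
$n=-1$ means that $\Theta(A)$ is empty.) Say that $\alpha$ \emph{dies} on an $A$-algebra $B$ if the induced map to $\Theta(B)$
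extends to the ball, and that it \emph{survives} on $B$ otherwise. If $\alpha$ dies on a filtered colimit, it dies on one of
its terms.

Call $s\in B$ \emph{negligible} if it is invertible modulo $(u,J)$. In this case $\Theta(B)\simeq\Theta(B_s)$. This follows
from descent for the cover of $\Spec B$ given by $s,u,y_2,\ldots,y_d$, since $\Theta$ is contractible wherever one of
$u,y_2,\ldots,y_d$ is invertible.

A \emph{chart} is a pair $(A',y)$, where $A'$ is an $A$-algebra of type $d$ with parameters $y,y_2,\ldots,y_d$. It is
\emph{good} if $\alpha$ survives on $A'$ and dies on $A'[1/y]$. Thus $(A,y_1)$ is good. The \emph{disc of depth $\delta>0$} in
a chart is
$$
D=A'_{[\delta,\infty]}=A'[z]/(u^\delta z-y).
$$

We will need expansions in a chart. Let $a\in A'$ be congruent modulo $(I,J)$ to a unit times $y^m$, and let $M>0$. Write
$a\equiv cy^m+u^\eps b\bmod J$ and apply (ii) $m$ times to $b$. We get
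\begin{equation}\label{eq:exp}
a\equiv c_my^m+\sum_{j<m}u^{\beta_j}c_jy^j\bmod J,
\end{equation}
where $c_m$ is a unit, $0<\beta_j\le M$, and $c_j$ is a unit unless $\beta_j=M$.

\medskip
\emph{Step 1. The local rings of a disc.} Let $D$ be as above, and let $k$ be the residue field of $A'$. For
$0<\gamma\le\delta$ we have $D/u^\gamma=(A'/(u^\gamma,y))[z]$. Hence $y_2,\ldots,y_d$ is a regular sequence on $D/u^\gamma$, and
$$
D/(u^\gamma,J)=W[z],\qquad W=A'/(u^\gamma,y,J).
$$
By (ii), every element of $W[z]$ is some $u^\beta$ times a polynomial with nonzero image in $k[z]$. The reduced ring of
$D/(u,J)$ is $k[z]$.

Let $\eta$ be the generic point of $\Spec k[z]\subset\Spec D$. By the above, $D_\eta$ has type $d-1$, so $\Theta(D_\eta)$ is
contractible. Let $x$ be a closed point of $\Spec k[z]$, of degree $\deg x$ over $k$, and let $q\in A'[z]$ be a monic lift of
its irreducible polynomial. Then $D/(u^\gamma,q)$ is free over $A'/(u^\gamma,y)$, and it follows that $(D_x,q)$ is a chart.
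The ring $D_\eta$ is obtained from $D_x[1/q]$ by inverting negligible elements. So $\Theta(D_x[1/q])$ is contractible, and
$(D_x,q)$ is good as soon as $\alpha$ survives on $D_x$.

Let $f,s\in D$ not vanish at $x$. After inverting a negligible element, $q$ and $s$ generate the unit ideal. So $\Theta$ takes
the square $(D_f;D_{fq},D_{fs};D_{fqs})$ to a cartesian square. The colimit over $s$ gives
\begin{equation}\label{eq:prod}
\Theta(D_f)\simeq\Theta(D_{fq})\times\Theta(D_x).
\end{equation}
Since $\alpha$ dies on $D_\eta$, it dies on $D[1/q_1\cdots q_r]$ for the polynomials $q_i$ attached to finitely many distinct
closed points. By~\eqref{eq:prod}, \emph{if $\alpha$ survives on $D$, then it survives on $D_x$ for some closed point $x$.}

\medskip
\emph{Step 2. In a good chart $(A',y)$, the map $\alpha$ survives on some disc.} In the ring
$\colim_{\delta\to0}A'_{[0,\delta]}$ the element $y$ divides every $u^\eps$, and inverting $y$ gives $A'[1/y]$. By (A3),
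$\alpha$ dies on this colimit, hence on $A'_{[0,\delta]}$ for some $\delta>0$. Let $D$ be the disc of depth $\delta$, and let
$x$ be its point $z=0$. By (A4), $\alpha$ does not become trivial in
$$
\Theta(A';\{0,\delta\})=\Theta(A'_{[0,\delta]})\times_{\Theta(D[1/z])}\Theta(D).
$$
By~\eqref{eq:prod} this space is $\Theta(A'_{[0,\delta]})\times\Theta(D_x)$. So $\alpha$ survives on $D_x$, and hence on $D$.

\medskip
\emph{Step 3. A disc that is deep or has a non-rational bad point.} Let $(A',y)$ be a good chart. By a disc \emph{over} it we
mean a disc in a chart $(A'',y'')$ equipped with a map of $A$-algebras $A'\to A''$ such that $\mm_{A'}A''=\mm_{A''}$. The last
condition says that $y$ is a unit multiple of $y''$ modulo $(I,J)$. We claim:

\emph{There are a disc $D$ over $(A',y)$, of depth $\delta$, and a closed point $x$ such that $\alpha$ survives on $D_x$, and
either $\delta\ge1$ or $\deg x>1$.}

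Let $\delta$ be the supremum of the depths of the discs over $(A',y)$ on which $\alpha$ survives. By Step 2, $\delta>0$. If one
of these depths is $\ge1$, the claim follows from Step 1. So assume $\delta\le 1$. We first show that the supremum is attained.

Choose such discs $D_k$, in charts $(A_k,y_k'')$, with depths $\delta_k\to\delta$. Let $\UU$ be a non-principal ultrafilter on
the positive integers. Put
$$
A^*=\prod\nolimits_\UU A_k,\qquad y^*=(y_k''),\qquad\pi=(u^{\delta_k}),\qquad D^*=A^*[z]/(\pi z-y^*).
$$
The map $\alpha$ survives on $\prod_\UU D_k$. Otherwise it would die on a finitely presented $A$-algebra mapping to this
ultraproduct, and such an algebra maps to some $D_k$. Since $D^*$ maps to $\prod_\UU D_k$, it survives on $D^*$. The sequence
$\pi,y^*$ is regular in $A^*$, so $\pi$ is a non-zero-divisor in $D^*$, and $D^*$ is torsion-free.

Let $\Sigma\subset A^*$ be the multiplicative set of the elements $(u^{\eps_k})$ with $\eps_k\ge0$ and $\lim_\UU\eps_k=0$. Each of
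them divides every $u^\eps$, $\eps>0$. By (A3), $\alpha$ survives on $\Sigma^{-1}D^*$. In $\Sigma^{-1}A^*$, an element
$(u^{\beta_k})$ with $(\beta_k)$ bounded is a unit times $u^\beta$, where $\beta=\lim_\UU\beta_k$. In particular,
$$
\Sigma^{-1}D^*\cong(\Sigma^{-1}A^*)[z]/(u^\delta z-y^*).
$$
It also follows from (ii) for the rings $A_k$ that every element of $\Sigma^{-1}A^*/(u,y^*,J)$ is a unit times some $u^\beta$.
Hence $\Sigma^{-1}A^*/(I,y^*,J)$ is a field or zero. It is not zero, since otherwise $0$ would be negligible in
$\Sigma^{-1}D^*$ and $\alpha$ would die there.

Let $A''$ be the localization of $\Sigma^{-1}A^*$ at the maximal ideal $(I,y^*,J)$. The injectivity conditions in (i) pass to
ultraproducts and localizations. So $(A'',y^*)$ is a chart. Its disc $D$ of depth $\delta$ is obtained from $\Sigma^{-1}D^*$ by
inverting negligible elements, so $\alpha$ survives on $D$.

We check that $D$ is a disc over $(A',y)$. By~\eqref{eq:exp} with $m=M=1$, in $A_k$ we have
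$y\equiv c_ky_k''+u^{\beta_k}c_k'\bmod J$. Here $c_k$ is a unit, and $c_k'$ is a unit unless $\beta_k=1$. If
$\lim_\UU\beta_k=0$, then $y$ is a unit in $A''$. This is impossible, because $\alpha$ dies on $A'[1/y]$. So
$\lim_\UU\beta_k>0$, and $y$ is a unit multiple of $y^*$ modulo $(I,J)$ in $A''$. Thus the supremum is attained by $D$.

By Step 1, $\alpha$ survives on some $D_x$. Suppose that $\deg x=1$, so that $x$ is given by $z=c$ with $c\in A''$. Replacing
the parameter $y^*$ by $y^*-u^\delta c$ does not change $D$, so we may assume $c=0$. By Step 2, $\alpha$ survives on a disc of
some depth $\delta'>0$ in the good chart $(D_x,z)$. That disc is an algebra over the disc of depth $\delta+\delta'$ in
$(A'',y^*)$, on which $\alpha$ therefore survives. This contradicts the definition of $\delta$. Hence $\deg x>1$, and the claim
is proved.

\medskip
\emph{Step 4. The limit.} Starting from $(A,y_1)$, apply Step 3 repeatedly. We get good charts $A^{(0)}=A,A^{(1)},\ldots$, where
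$A^{(n+1)}$ is the local ring at a closed point $x_n$ of a disc $D^{(n)}$ over $A^{(n)}$. Its depth $\delta_n$ satisfies
$\delta_n\ge1$ unless $\deg x_n>1$. The map $\alpha$ survives on $A^{(\infty)}=\colim A^{(n)}$. We obtain a contradiction by
showing that $A^{(\infty)}$ has type $d-1$, with parameters $y_2,\ldots,y_d$.

This ring is local and torsion-free, and (i) holds by Step 1. We verify (ii) for $\gamma=1$. Let $b\in A^{(n)}$, $n\ge1$. By the
description of $W[z]$ in Step 1, applied repeatedly, either $b\in(u,J)$, or $b\equiv u^\beta a\bmod J$ with $a\notin(I,J)$. It
suffices to treat $a$. The ring $A^{(n)}/(I,J)$ is a discrete valuation ring, and the first parameter of the chart is a
uniformizer. Let $m$ be the order of $a$ in this ring. We use induction on $m$, for all $n$ at once. If $m=0$, then $a$ is a
unit.

Let $m>0$. Expand $a$ by~\eqref{eq:exp}, with $M>m\delta_n$, in the chart of $D^{(n)}$. Substitute $u^{\delta_n}z$ for the
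parameter. Then $a\equiv u^{\beta'}a'\bmod J$ in $D^{(n)}$, where $\beta'$ is the least of the numbers $m\delta_n$ and
$\beta_j+j\delta_n$. The image of $a'$ in the polynomial ring over the residue field is nonzero of degree $\le m$, and its
degree is $m$ only if $\beta'=m\delta_n$. So the order $m'$ of $a'$ in $A^{(n+1)}/(I,J)$ satisfies $m'\deg x_n\le m$. If $m'<m$,
the induction hypothesis applies to $a'$. If $m'=m$, then $\deg x_n=1$ and $\beta'=m\delta_n\ge1$, so $a\in(u,J)$ in
$A^{(n+1)}$. This proves (ii).
\end{proof}

For a ring or a scheme $T$ write $T_\Lambda$ for its base change from $\ZZ$ to $\Lambda$.

\begin{thm}\label{thm:descent}
For every regular ring $R$ of finite Krull dimension, $LQ(R_\Lambda)\to\HH(R_\Lambda)$ is an equivalence.
\end{thm}
\begin{proof}
Both sides define Zariski sheaves on $\Spec R$. On a Noetherian space of finite dimension, equivalences of sheaves can be
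checked on stalks~\cite[\S 7.2]{Lu}. By induction on the dimension, we may thus assume that $R$ is local and that
$LQ(U_\Lambda)\simeq\HH(U_\Lambda)$ for the punctured spectrum $U$ of $R$. Let $y_1,\ldots,y_d$ be a regular system of
parameters of $R$.

Fix a point of $\HH(R_\Lambda)$. For an $R_\Lambda$-scheme $T$, let $\Phi(T)$ be the fibre of $LQ(T)\to\HH(T)$ over it. We must
show that $\Phi(R_\Lambda)$ is contractible. Choose a point of the contractible space $\Phi(U_\Lambda)$. For an
$R_\Lambda$-algebra $B$, let $\Theta(B)$ be the fibre of $\Phi(B)\to\Phi(U_B)$ over this point, where $U_B=U\times_R\Spec B$.
Then $\Theta(R_\Lambda)\simeq\Phi(R_\Lambda)$.

The space $\Phi(U_B)$ is a finite limit of the spaces $\Phi(B[1/y_{i_1}\cdots y_{i_r}])$. So $\Theta$ is admissible by
Lemmas~\ref{lem:LQ} and~\ref{lem:H}. If some $y_i$ is invertible in $B$, then $U_B=\Spec B$ and $\Theta(B)$ is contractible. If
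$B$ has type $0$ and no $y_i$ is invertible, then all $y_i$ lie in $I$, so $u$ is invertible on $U_B$. In that case $\Theta(B)$
is contractible by (A2) and Lemma~\ref{lem:type0}.

Let $A$ be the localization of $R_\Lambda$ at $(I,y_1,\ldots,y_d)$. It has type $d$: the ring $R_\Lambda/u^\gamma$ is free over
$R$, and $A/(y_1,\ldots,y_d)$ is a localization of the monoid algebra of $\RR_{\ge0}$ over a field. The elements inverted in
$A$ are units modulo $(u,y_1,\ldots,y_d)$. As in the previous proof, it follows that $\Theta(R_\Lambda)\simeq\Theta(A)$. This
space is contractible by Theorem~\ref{thm:van}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We recall the Demazure resolutions over $\ZZ$~\cite[\S 3]{Fa}. The underlying set of $\Gr$ is the disjoint union of the Iwahori
Schubert cells $C_w\cong\mathbb A^{\ell(w)}_\ZZ$. The closure of $C_w$ is the union of $C_w$ and finitely many cells of smaller
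dimension. A morphism from a quasi-compact scheme to $\Gr$ meets only finitely many cells. For each $w$ there is a projective
$\ZZ$-scheme $Y_w$ mapping onto the closure of $C_w$, with closed subschemes $Y_w^1,\ldots,Y_w^{\ell(w)}$. The preimage of $C_w$
is the complement of $\partial Y_w=\bigcup_iY_w^i$, and it maps isomorphically onto $C_w$. The scheme $Y_w$ and all
intersections of the $Y_w^i$ are iterated Zariski locally trivial $\mathbb P^1$-bundles over $\ZZ$.

\begin{lem}\label{lem:lift}
Let $R$ be a regular local ring and $g\in X(R)$. There are a polynomial $\Lambda_0$-algebra $P$ and a map $P\to R_\Lambda$ such
that $g(t/u)=eh$, where $e$ comes from $X(P_u)$ and $h\in X^+(R_\Lambda)$.
\end{lem}
\begin{proof}
For a field $K$ let $V_K$ be the localization of $K_\Lambda$ at $I$. It has type $0$. If $B$ is a domain with fraction field
$K$, then $B_\Lambda[1/u]\cap IV_K=IB_\Lambda$. Hence
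\begin{equation}\label{eq:inj}
Q(B_\Lambda)\to Q(V_K)\quad\text{is injective.}
\end{equation}

Let $T$ be a Noetherian scheme with a morphism $g_T\colon T\to X$. By Lemma~\ref{lem:type0}, every point $x\in T$ gives a map
$$
\HH(T_\Lambda)\to\HH(V_{\kappa(x)})\simeq LQ(V_{\kappa(x)})\to Q(V_{\kappa(x)}).
$$
Let $\KK(T)\subset\HH(T_\Lambda)$ be the union of the components that are sent to the coset of $g_T(t/u)$ for all $x\in T$. In a
Zariski cover or an abstract blow-up square, every point of the base lifts with the same residue field. Therefore $\KK$
inherits descent for these from $\HH$.

Suppose that $T=\Spec B$ is a nonempty principal open subset of an affine space over $\ZZ$. By Theorem~\ref{thm:descent} and
Lemma~\ref{lem:std}, $\HH(T_\Lambda)$ is equivalent to the set $Q(B_\Lambda)$. By~\eqref{eq:inj}, the subset $\KK(T)$ consists of
the single coset of $g_T(t/u)$. By Zariski descent, $\KK(T)$ is contractible whenever $T$ is covered by open subsets of affine
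spaces over $\ZZ$.

For a $\ZZ$-scheme $Y$ of finite type over $\Gr$ put $\KK'(Y)=\KK(Y\times_{\Gr}X)$. Since $X$ is open in $\Gr$, the space $\KK'$
is contractible on $Y_w$ and on all intersections of the $Y_w^i$. Descent for closed covers shows that $\KK'(\partial Y_w)$ is
contractible too. Now let $Z\subset\Gr$ be a reduced closed subscheme that is a finite union of cells. Let $C_w\subset Z$ be a
cell of maximal dimension. It is open in $Z$; put $Z'=Z\setminus C_w$. The abstract blow-up $Y_w\to Z$ with centre $Z'$ gives
$$
\KK'(Z)\simeq\KK'(Y_w)\times_{\KK'(\partial Y_w)}\KK'(Z')\simeq\KK'(Z').
$$
By induction on the number of cells, $\KK'(Z)$ is contractible.

The morphism $g\colon\Spec R\to X$ factors through $Z\times_{\Gr}X$ for some such $Z$. Hence $\KK(\Spec R)$ is nonempty. By
Theorem~\ref{thm:descent}, a point of it comes from $\pi_0LQ(R_\Lambda)$. So it is represented by an element of
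$Q(P)=X(P_u)/X^+(P)$, where $P$ is the zeroth term of a polynomial resolution of $R_\Lambda$. The image of this element in
$Q(R_\Lambda)$ agrees with the coset of $g(t/u)$ over the generic point of $\Spec R$. By~\eqref{eq:inj} the two are equal.
\end{proof}

We use the following known facts, in which $G$ is simply connected of isotropic rank $\ge2$ and $B$ is any ring.
\begin{enumerate}
\item[(E1)] $G(\ZZ[x_1,\ldots,x_n])=E(\ZZ[x_1,\ldots,x_n])$~\cite[Corollary 1.2]{St20}.
\item[(E2)] An element of $G(B)$ congruent to $1$ modulo the Jacobson radical lies in $E(B)$~\cite[Proposition 2.1]{St24}.
\item[(E3)] If $f\in B[w]$ is monic, then $K_1^G(B[w])\to K_1^G(B[w]_f)$ is injective~\cite[Lemma 2.7]{St16}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Polynomial rings over $R$ are regular, so it suffices to treat $n=1$. The equality~\eqref{eq:main} can be checked at the maximal
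localizations of $R$~\cite[Lemma 2.5]{St20}. Over a normal Noetherian domain it follows from the simply connected
case~\cite[Lemma 3.5]{St20}. So we may assume that $R$ is local and $G$ is simply connected. We must show that every
$g\in X(R)$ lies in $E(R[t])$.

Write $g(t/u)=eh$ as in Lemma~\ref{lem:lift}, and let $\tilde e\in X(P_u)$ map to $e$. For large $r$, the element
$\tilde e(u^rt)$ lies in $X(P)$. The ring $P$ is a filtered colimit of polynomial rings over $\ZZ$, so $\tilde e(u^rt)$ is
elementary by (E1). Substituting $t/u^r$ for $t$ shows that $\tilde e$ is elementary over $P_u[t]$. Thus
$e\in E(R_\Lambda[1/u][t])$.

Choose a finitely generated free submonoid of $\RR_{\ge0}$ that contains $1$, all exponents of $u$ occurring in $h$, and the
absolute values of all exponents occurring in an elementary factorization of $e$. Send the monomials corresponding to its basis
to a single variable $v$. Then $u$ goes to $v^m$ for some $m\ge1$. With $B=R[t]$ and $w=v^{-1}$ we obtain
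$$
g(tw^m)=e'h',\qquad e'\in E(B[v^{\pm1}]),\qquad h'\in G(B[v]),\qquad h'\equiv1\bmod v.
$$
By (E2), $h'$ becomes elementary over the localization of $B[v]$ at $1+vB[v]$. Every element of $1+vB[v]$ is a power of $v$ times
a monic polynomial in $w$. Hence $g(tw^m)\in E(B[w]_f)$ for some monic $f\in B[w]$. By (E3), $g(tw^m)\in E(B[w])$. Setting $w=1$
gives $g\in E(R[t])$.
\end{proof}

\end{document}
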